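\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}\newcommand{\aA}{\mathbb A}\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}\newcommand{\w}{\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\mA}{\mathcal A}\newcommand{\mM}{\mathcal M}\newcommand{\mU}{\mathcal U}
\newcommand{\mV}{\mathcal V}\newcommand{\mT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Symplectomorphism groups of positive rational 4-manifolds]{Lagrangian root systems and the symplectomorphism group of positive rational 4-manifolds}
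\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\w)$ be a symplectic blow-up of the projective plane with $c_1\cdot[\w]>0$. We show that $\pi_1(Symp(X,\w))$ is free Abelian and compute its rank from the root system of Lagrangian spheres. This proves the rank conjecture of J.~Li and T.-J.~Li for all forms when $\chi(X)\le 12$. We show that the conjecture fails when $\chi(X)=13$. Along the way we identify the symplectic mapping class groups of the monotone del Pezzo surfaces of degrees $1,2,3$, and prove that the moduli space in degree $1$ is aspherical.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\w)$ be a symplectic rational surface, $Symp(X,\w)$ its symplectomorphism group, and $Symp_h(X,\w)$ the subgroup acting trivially on homology. Write $X_k=\CC P^2\#k\overline{\CC P^2}$, so that $\chi(X_k)=k+3$. Following \cite{LLW}, call $\w$ {\bf positive} if $c_1\cdot[\w]>0$. This is automatic for $k\le9$. The classes of Lagrangian spheres form a finite root system $\Gamma_L$, and $r^+$ denotes its number of positive roots.

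For $\chi(X)\le7$, J.~Li and T.-J.~Li \cite{LL} proved that
$\pi_1(Symp(X,\w))=\ZZ^{N_\w}\oplus\pi_1(Symp(X,\w_{mon}))$,
where $N_\w$ counts the classes of symplectic $(-2)$-spheres and $\w_{mon}$ is monotone. They conjectured that for larger rational surfaces
\begin{equation}\label{conj}
r^++\rk\pi_1(Symp_h(X,\w))-\rk\pi_0(Symp_h(X,\w))=\tfrac12(\chi(X)-2)(\chi(X)-3).
\end{equation}
Here the rank of a group is that of its abelianization; see also \cite[Conjecture 3.13]{LW19}. Li, Li and Wu \cite{LLW22} proved \eqref{conj} for $X_5$. For more blow-ups there are McDuff's upper bounds \cite{McD08}, the stability theorem of \cite{ALLP} for $k\le9$, and descriptions by configurations of points for suitable blow-up sizes \cite{AnKP}. For positive forms, $\pi_0(Symp_h)$ is computed in \cite{LLW} unless $\Gamma_L$ has a component of type $\EE$. That case is reduced there to the monotone $X_6,X_7,X_8$ and left open.

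\subsection{$\pi_1(Symp(X,\w))$ and $\Gamma_L$}

\begin{thm}\label{main}
Let $\w$ be a positive symplectic form on $X_k$, $k\ge1$, and let $n_1,\dots,n_s$ be the ranks of the irreducible components of $\Gamma_L$. Then
\[
\pi_1(Symp(X_k,\w))\cong\ZZ^{\rho},\qquad \rho=\binom{k+1}2-\sum_{i=1}^s\binom{n_i+1}2 .
\]
\end{thm}

\begin{cor}\label{rank}
The identity \eqref{conj} holds for every positive symplectic rational surface. In particular it holds for every symplectic form when $\chi(X)\le12$.
\end{cor}

The bound $12$ is sharp, and positivity cannot be weakened to $c_1\cdot[\w]\ge0$.

\begin{thm}\label{sharp}
There are forms on $X_{10}$ with $c_1\cdot[\w]=0$ and $\Gamma_L=\emptyset$ for which $Symp_h(X_{10},\w)$ is connected and its fundamental group has rank $54$. For them the two sides of \eqref{conj} are $54$ and $55$.
\end{thm}

\subsection{Monotone surfaces and their moduli}

We prove Theorem \ref{main} by blowing down one sphere at a time. The main difficulty lies in the monotone steps. For $4\le k\le8$ let $M_k$ be the moduli space of marked del Pezzo surfaces of degree $9-k$, that is, of ordered $k$-tuples in general position in $\CC P^2$. Its universal family gives a map $M_k\to BSymp_h(X_k,\w_{mon})$, as in Seidel \cite{Sei08}. The cases $k=4,5$ are understood by \cite{Sei08,Eva11}.

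\begin{thm}\label{mon}
For $k=6,7,8$ this map induces an isomorphism $\pi_1(M_k)\cong\pi_0(Symp_h(X_k,\w_{mon}))$, and $\pi_1(Symp(X_k,\w_{mon}))=0$. For $k=6$ the identity component of $Symp(X_k,\w_{mon})$ is weakly contractible.
\end{thm}

It follows that the Torelli groups $\pi_0(Symp_h)$ of positive forms of type $\EE$ are finitely presented, which answers a question in \cite{LLW}.

The vanishing of $\pi_1$ rests on $\pi_2(M_k)=0$. The space $M_6$ is aspherical by Allcock \cite{All00}, and $M_7$ by Harris's theorem on plane quartics \cite{Har}. We supply the remaining case.

\begin{thm}\label{asph}
The space $M_8$ is aspherical.
\end{thm}

The key step is a CAT(0) theorem for covers branched along the braid arrangement, Theorem \ref{cat}.

\medskip
{\bf List of some notations.}\\
$\bullet$ $\mA_u$: the almost complex structures tamed by some symplectic form of class $u$.\\
$\bullet$ $\mM_u$: the homotopy quotient of $\mA_u$ by the homologically trivial diffeomorphisms.\\
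$\bullet$ A $J$-cycle: a finite sum of simple $J$-holomorphic curves, possibly with repetitions.\\
$\bullet$ An $m$-connected map: one that is bijective on $\pi_i$ for $i<m$ and onto on $\pi_m$.

\section{Tamed almost complex structures and blowing down}\label{s:down}

In this section $k\ge4$. We identify $H_2$ with $H^2$, and all almost complex structures have canonical class $K=-3H+\sum E_i$.

\subsection{General facts}

Put $l_1=H-E_1-E_2-E_3$ and $l_i=E_{i-1}-E_i$ for $2\le i\le k$. The reflections in these classes generate a group $W$, and the $W$-orbit of the $l_i$ is the set of roots. Every root is a nonnegative or a nonpositive combination of the $l_i$. A class $u=H-\sum c_iE_i$ is {\bf reduced} if $c_k>0$ and all $u\cdot l_i\ge0$. We use the following known results.

\begin{enumerate}
\item[(F1)] Up to scaling and diffeomorphism, the symplectic classes are the reduced classes $u$ with $u^2>0$. The set of exceptional classes depends only on $K$ and is $W$-invariant, and distinct members pair nonnegatively. The class of an embedded symplectic $(-2)$-sphere is a root, and $\Gamma_L$ consists of the roots orthogonal to $u$. See \cite{LL01,LW12} and \cite[Section 2]{LLW}.
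\item[(F2)] For reduced $u$, the class $E_k$ has minimal area among exceptional classes \cite{LL}. An exceptional class of minimal area has an embedded $J$-holomorphic representative for every $J\in\mA_u$ \cite[Lemma 1.2]{Pin08}.
\item[(F3)] A positive symplectic class is a finite positive combination of exceptional classes \cite[Theorem 2.1]{LLW}. This is based on \cite{LZ15}.
\item[(F4)] If $J\in\mA_u$ and $Z$ is an embedded $J$-curve, then $J\in\mA_{u+tZ}$ whenever $t\ge0$ and $(u+tZ)\cdot Z>0$. This is the inflation lemma of McDuff and Buse, as proved for tamed $J$ in \cite{CPP}.
\end{enumerate}

Homologically trivial diffeomorphisms act transitively on the symplectic forms of class $u$, and these form a space weakly equivalent to $\mA_u$ \cite{McD01,ALLP}. Hence
\[
\mM_u\simeq BSymp_h(X_k,\w),\qquad [\w]=u .
\]
We represent maps into such homotopy quotients by smooth families of almost complex manifolds. Note that $\mA_u$ is $C^0$-open.

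\subsection{Mild almost complex structures}

A simple curve of class $A$ and genus $g$ has index $2(g-1-K\cdot A)$. Call a tamed $J$ {\bf mild} if it has at most one simple curve of negative index, and that index is $-2$. By transversality, all members of a generic family of dimension at most $3$ are mild. By adjunction, the curves of negative square for a mild $J$ are exceptional spheres and at most one further curve, which is an embedded $(-2)$-sphere or an embedded $(-1)$-torus.

\begin{lma}\label{tame}
Let $J$ be tamed and let $u$ be a positive symplectic class. Then $J\in\mA_u$ in each of the following cases.
\begin{enumerate}
\item[(a)] Every exceptional class is a sum of classes of embedded $J$-curves on which $u$ is positive.
\item[(b)] The simple $J$-spheres of negative square are exceptional, apart from at most one embedded $(-2)$-sphere $C$, and $u\cdot C>0$ if $C$ exists.
\end{enumerate}
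\end{lma}

\begin{proof}
(a) Let $J\in\mA_{u_0}$. For small $\eps>0$, (F3) gives $u-\eps u_0=\sum a_iZ_i$ with $a_i>0$, $Z_i$ embedded and $u\cdot Z_i>0$. Each $Z_i$ has positive area along the whole segment from $\eps u_0$ to $u$. So for large $m$ we can inflate by $a_i/m$ along each $Z_i$ in turn, and repeat this $m$ times.

(b) An exceptional class $E$ has a stable $J$-holomorphic representative of genus zero. Some component pairs negatively with $E$, and this component has negative square. If $C$ is absent or $E\cdot C\ge0$, the component is exceptional, so it has class $E$ by (F1). If $E\cdot C=-m<0$, the reflected class $E'=E-mC$ is exceptional and $E'\cdot C>0$. Thus $E'$ is embedded and $E=E'+mC$. Now apply (a).
\end{proof}

\subsection{Blowing down the smallest sphere}

Let $k\ge5$ and let $u$ be a positive reduced symplectic class. Then so is $\bar u=H-\sum_{i<k}c_iE_i$ on $X_{k-1}$. For $J\in\mA_{\bar u}$, let $\Sigma_J$ be the union of the $J$-spheres in the exceptional classes of area $c_k$. They exist by (F2). If $k=8$ and $u$ is monotone, we also include in $\Sigma_J$ the set $R_J$ of singular points of $J$-cycles of class $-K$. Let
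\[
\mU\longrightarrow\mM_{\bar u}
\]
be the homotopy quotient of the space of pairs $(J,p)$ with $p\in X_{k-1}\setminus\Sigma_J$.

On a monotone $X_j$ with $j\le7$, the Hodge index inequality and adjunction show that a simple curve with $c_1=1$ is exceptional. So a reducible cycle with $c_1=2$ consists of two exceptional spheres. We use this repeatedly.

The next result refines the blow-down arguments of \cite{McD08,LLW}.

\begin{prp}\label{down}
Blowing down $E_k$ defines a $3$-connected map $\mM_u\to\mU$. It is a weak equivalence if $u$ is monotone and $k\le6$.
\end{prp}

\begin{proof}
{\bf Step 1.} The condition $p\notin\Sigma_J$ is $C^0$-open. For the exceptional spheres this is Gromov compactness, which holds for $C^0$-convergent structures \cite{IS00}. For $R_J$, let $(J_m,p_m)\to(J,p)$ with $p$ on no exceptional sphere, and let $C_m\to C$ be anticanonical cycles with $C_m$ singular at $p_m$. If $C$ were smooth at $p$, one of the two spheres through $p$ in the classes $H-E_1$, $H-E_2$ would meet it there with multiplicity $1$. But the corresponding sphere through $p_m$ meets $C_m$ at $p_m$ with multiplicity at least $2$, a contradiction.

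{\bf Step 2.} For $J\in\mA_u$, identify the germ of $X_k$ along the sphere of class $E_k$ with the germ of $\mathcal O(-1)$ along its zero section, complex linearly on the tangent spaces at points of the sphere. Modulo $GL_2(\CC)$ this is a contractible choice. Let $\mM_u'$ classify families with such an identification that is holomorphic. Interpolating between $J$ and the standard structure in a thin neighborhood is a $C^0$-small homotopy, and it is constant where the identification is already holomorphic. Hence $\mM_u'\simeq\mM_u$. In the same way, by Step 1, $\mU\simeq\mU'$, where $\mU'$ classifies pairs with a holomorphic chart at $p$ modulo $GL_2(\CC)$.

{\bf Step 3.} Holomorphic blow-down $\pi$ identifies $\mM_u'$ with an open part of $\mU'$. Indeed, by Sullivan's duality \cite{Sul76}, a class contains a taming form if and only if it is positive on all nonzero closed positive currents. Such a current $T$ on the blow-down has a plurisubharmonic potential near $p$. It therefore pulls back to a closed positive current, and $\bar u\cdot T=u\cdot\pi^*T>0$. So the blow-down $J$ lies in $\mA_{\bar u}$. Also $p\notin\Sigma_J$, since otherwise a proper transform would have nonpositive $u$-area.

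{\bf Step 4.} Take a family in $\mU'$ over a disc of dimension at most $3$. Its blow-ups are tamed, and after a small perturbation away from $p$ they are mild. By Lemma \ref{tame}(b), $3$-connectedness follows if $u\cdot C>0$ for any $(-2)$-sphere $C$ of such a blow-up.

The number $m=C\cdot E_k\ge0$ is the coefficient of $l_k$ in the root $C$. If $m=0$, then $u\cdot C=\bar u\cdot C>0$. If $m>0$, then $C$ is a positive root, so $u\cdot C\ge0$. Suppose equality holds, so that $C\in\Gamma_L$. The coefficient of $l_k$ in the highest root of its component of $\Gamma_L$ is $1$, except for $\EE_8$. In that case $k=8$, and the only root with coefficient $2$ is $3H-E_1-\dots-E_7-2E_8$. So $\pi(C)$ is either an exceptional sphere of area $c_k$ through $p$, or an anticanonical curve singular at $p$. Both contradict $p\notin\Sigma_J$.

{\bf Step 5.} Let $u$ be monotone, $k\le6$ and $(J,p)\in\mU'$. The exceptional classes of $X_k$ are $E_k$, those of $X_{k-1}$, and the classes $F-E_k$ with $F$ the class of a sphere of square $0$. Since $p$ is on no exceptional sphere, the stable curve of class $F$ through $p$ is irreducible, hence embedded. Lemma \ref{tame}(a) now gives $\mM_u'=\mU'$.
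\end{proof}

\section{Asphericity of $M_8$}\label{s:asph}

This section proves Theorem \ref{asph} and is independent of the others. For a Riemannian manifold $V^\circ$, write $\widehat V$ for the metric completion of its universal cover.

\subsection{Flat metrics on the braid arrangement}

Let $V=V_n=\CC^n/\CC(1,\dots,1)$, and let $V^\circ$ be the set where the coordinates are distinct. Fix $0<\mu<1/n$ and put $a=1-n\mu$. For $w\in V$ let $\partial_w=\sum w_i\partial_i$. The Lauricella system is
\begin{equation}\label{epd}
(z_i-z_j)\partial_i\partial_jf=\mu(\partial_i-\partial_j)f\qquad(i\ne j).
\end{equation}
By translation invariance it is equivalent to
\[
\partial_w^2f=\mu\Gamma_wf,\qquad \Gamma_w=-\sum_{i<j}\frac{(w_i-w_j)^2}{z_i-z_j}(\partial_i-\partial_j).
\]
Its holomorphic solutions are the affine functions of a flat torsion-free connection on $V^\circ$. This connection has a parallel K\"ahler metric $g_\mu$, unique up to scale, with the following properties \cite{Thu98,CHL05}.

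\begin{enumerate}
\item[(L1)] The completion of $V^\circ$ is $V$, and it is a polyhedral cone. Near a point whose coordinates coincide in groups of sizes $n_1,\dots,n_r$, it is isometric to $\CC^{r-1}\times\prod V_{n_i}$, with the same $\mu$. The cone angles are $2\pi(1-2\mu)<2\pi$, so shortest paths between points of $V^\circ$ stay in $V^\circ$ (see \cite[Section 2]{PP16}).
\item[(L2)] For $\mu=1/6$ and $n=2,3,4,5$, the quotient $V/S_n$ is isometric to $\CC^{n-1}/G$, where $G$ is the complex reflection group $\ZZ_3,G_4,G_{25},G_{32}$ respectively. The diagonals correspond to the mirrors.
\end{enumerate}

\begin{thm}\label{cat}
For $n\ge2$ and $0<\mu<1/n$, the space $(\widehat V_n,g_\mu)$ is CAT(0).
\end{thm}

The case $n=3$ is contained in Panov--Petrunin \cite{PP16}. The analogous statement for $\mu=0$ was conjectured by Allcock \cite{All13}; see \cite{PP26}. Our plan is to shrink the unit sphere of $V$ monotonically by letting $\mu$ increase to $1/n$.

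We first write a potential for $g_\mu$, as a complex analogue of Carlson's Dirichlet averages. Represent points of $\mathbb P(V^*)$ by unit vectors $\xi$ with $\sum\xi_i=0$, and set
\[
d\nu=\prod_i|\xi_i|^{2\mu-2}\,d\mathrm{vol},\qquad \Psi(z)=\int_{\mathbb P(V^*)}|\xi(z)|^{2a}\,d\nu .
\]
For $z\in V^\circ$ the hyperplanes $\xi_i=0$ and $\xi(z)=0$ cross normally, so $\Psi$ is smooth in $(z,\mu)$. Let $\av{\,\cdot\,}$ denote the mean for the probability measure $|\xi(z)|^{2a}d\nu/\Psi(z)$, and put $\zeta=\xi(w)/\xi(z)$. As $a>0$, we may differentiate twice under the integral:
\begin{equation}\label{mom}
\partial_w\Psi=a\Psi\av\zeta,\qquad \partial_w\bar\partial_w\Psi=a^2\Psi\av{|\zeta|^2},\qquad \partial_w^2\Psi=-n\mu a\Psi\av{\zeta^2}.
\end{equation}

\begin{lma}
The function $\Psi$ satisfies \eqref{epd}, and we may take $g_\mu(w,w)=\partial_w\bar\partial_w\Psi$.
\end{lma}

\begin{proof}
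Let $I=|\xi(z)|^{2a}\prod|\xi_l|^{2\mu-2}$ on $V^*$. Then
\[
\Big(\frac{\partial}{\partial\xi_i}-\frac{\partial}{\partial\xi_j}\Big)\frac{\xi_i\xi_j\,I}{\xi(z)}
=\Big((a-1)(z_i-z_j)\frac{\xi_i\xi_j}{\xi(z)^2}-\mu\frac{\xi_i-\xi_j}{\xi(z)}\Big)I .
\]
This is homogeneous of degree $-\dim_{\mathbb R}V^*$. Apply Stokes' theorem on a spherical shell. The contributions of the two spheres cancel, and the hyperplanes contribute nothing because $a,\mu>0$. So the right side integrates to zero on the unit sphere, which is \eqref{epd}. Since $\Psi$ is real, it also solves the conjugate system. In affine coordinates $x$ it is thus of degree at most one in each of $x$ and $\bar x$. Hence $\partial\bar\partial\Psi$ is parallel, and it is positive by \eqref{mom}.
\end{proof}

By \eqref{mom}, $\grad\Psi$ is $2/a$ times the real Euler field, and $\Psi$ is the squared distance to $0$. Put $L_\mu^\circ=\{z\in V^\circ:\Psi(z)=1\}$.

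\subsection{A contracting flow}

Fix $n\ge3$ and $\mu_0\in(0,1/n)$.

\begin{lma}\label{aniso}
There is $\delta>0$ such that $\av{(\im\zeta)^2}\ge\delta\av{|\zeta|^2}$ for all $\mu\in[\mu_0,1/n)$ and all vectors $w$ tangent to $L_\mu^\circ$.
\end{lma}

\begin{proof}
By \eqref{mom}, $\av\zeta$ is purely imaginary. So it suffices to prove, for arbitrary $z$ and $w$, that the variance of $\zeta$ is at most a constant times that of $\im\zeta$. Subtracting a multiple of $z$ from $w$ and scaling by positive numbers, we may assume that $z,w$ are orthonormal in the Euclidean metric. We show that $\av{|\zeta|^2}\le C\av{(\im\zeta-c)^2}$ for all real $c$.

Given $\xi$, put $r=|\xi(z)|$ and $m=\max(1,|\zeta(\xi)|)$. By changing $\xi(w)$ if $|\zeta|<1$, and then rotating the phase of $\xi(z)$, we find a point $\xi'$ within $O(r)$ of $\xi$ with $|\zeta(\xi')|=m$, $|\im\zeta(\xi')-c|\ge m$, and $|\xi'(z)|$ comparable to $r$. Let $B,B'$ be the balls of radius $\eps r$ about $\xi,\xi'$, with $\eps$ small and fixed. Then $|\zeta|\le2m$ on $B$, and $|\im\zeta-c|\ge m/2$ on $B'$.

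Locally $\nu$ is comparable to a product of power weights with exponents in $[2\mu_0-2,0]$, so it is doubling, uniformly in $\mu$. Therefore $B$ and $B'$ have comparable mass for $|\xi(z)|^{2a}d\nu$. Take a Whitney cover of $\{\xi(z)\ne0\}$ by balls $B$. The corresponding balls $B'$ have bounded overlap, and summing gives the inequality.
\end{proof}

\begin{prp}\label{flow}
For $\mu_0\le\mu\le\mu'<1/n$ there is a flow of diffeomorphisms $\Theta:L_\mu^\circ\to L_{\mu'}^\circ$ such that, with $a'=1-n\mu'$,
\[
(a'/a)\,|w|\le|d\Theta(w)|\le(a'/a)^\delta\,|w| .
\]
\end{prp}

\begin{proof}
Let a dot denote $\partial/\partial\mu$, and put $v=-\frac14\grad(\dot\Psi+\frac na\Psi)$. The Euler field sends $\Psi$ to $2a\Psi$, and $\dot\Psi$ to $2a\dot\Psi-2n\Psi$. Hence $\dot\Psi+v\Psi=0$, so the flow of $v$ with time $\mu$ preserves $\{\Psi=1\}$.

For any real function $f$,
\[
(\mathcal L_{\grad f}\,g)(w,w)=4\partial_w\bar\partial_wf+4\re(\partial_w^2-\mu\Gamma_w)f .
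\]
Differentiating \eqref{epd} in $\mu$ gives $(\partial_w^2-\mu\Gamma_w)\dot\Psi=\Gamma_w\Psi=\partial_w^2\Psi/\mu$. Together with \eqref{mom} this yields
\begin{equation}\label{strain}
(\dot g+\mathcal L_vg)(w,w)=-\frac na\,g(w,w)-\frac1\mu\re\partial_w^2\Psi
=-\frac{2n}a\,\frac{\av{(\im\zeta)^2}}{\av{|\zeta|^2}}\,g(w,w).
\end{equation}
Since $\dot a=-n$, Lemma \ref{aniso} gives the stated bounds wherever the flow exists.

It remains to show that a trajectory stays away from the diagonals while $\mu$ stays in a compact interval. Let $D(z,\mu)$ be the minimum of the distances $d_\mu(z,\tau z)$ in $V$ over all transpositions $\tau$. By (L1), $D$ is realized by a path in $V^\circ$, and it is strictly less than twice the distance from $z$ to the diagonals. So nearly minimizing paths for nearby $(z,\mu)$ lie in a fixed compact subset of $V^\circ$, and $D$ is continuous. The flow commutes with $S_n$. Transporting a minimizing path for a short time in either direction, we see from \eqref{strain} that $\log D$ has local Lipschitz constant at most $n/a$ along a trajectory. Thus $D$ is bounded below along it.

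On the other hand, on bounded sets $\Psi$ is plurisubharmonic and uniformly H\"older, with some exponent $\alpha>0$. So the mean of its Euclidean Laplacian on a ball of radius $r$ is $O(r^{\alpha-2})$. The function $f=d_\mu(z,\cdot)$ satisfies $|df|^2\le C\Delta\Psi$. Morrey's lemma, used as in \cite{YLi}, gives $d_\mu(z,z')\le C|z-z'|^{\alpha/2}$. So $D$ tends to $0$ at the diagonals, uniformly in $\mu$, and the trajectory cannot approach them.
\end{proof}

We need two facts about a complete, locally CAT(1) length space. They go back to Alexander--Bishop and Bowditch; see \cite[Chapter 9]{AKP}.
\begin{enumerate}
\item[(C1)] If every loop shorter than $2\pi$ contracts through such loops, the space is CAT(1).
\item[(C2)] A path $\gamma$ shorter than $\pi$ determines a unique continuous family of local geodesics from $\gamma(0)$ to $\gamma(t)$, starting with the constant one. They are no longer than $\gamma|_{[0,t]}$. The last one is unchanged by homotopies of $\gamma$, with fixed ends, through paths shorter than $\pi$.
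\end{enumerate}

\begin{proof}[Proof of Theorem \ref{cat}]
The space $\widehat V$ is the Euclidean cone on $\widehat L_\mu$, so we must show that $\widehat L_{\mu_0}$ is CAT(1). For $n=2$ it is a line. Let $n\ge3$ and argue by induction. The local fundamental groups in (L1) inject into the pure braid group, as one sees by forgetting strands. So away from its apex, $\widehat V$ is locally a product of a Euclidean space and spaces $\widehat V_{n_i}$ with $n_i<n$. Thus every $\widehat L_\mu$ is locally CAT(1). It is simply connected, because loops can be pushed into its regular part. The maps $\Theta$ lift to these spaces with the same bounds.

Let $\gamma_1,\gamma_2$ be paths in $\widehat L_{\mu_0}$ with the same ends and lengths at most $\ell<\pi$. Their images in every $\widehat L_\mu$, $\mu\ge\mu_0$, have length at most $\ell$. Call $\mu$ good if these images are homotopic through paths shorter than $\pi$. There is a homotopy from $\gamma_1$ to $\gamma_2$ through paths of bounded length, so by Proposition \ref{flow} all $\mu$ close to $1/n$ are good.

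If $\mu'$ is good, (C2) joins both images to one local geodesic through paths of length at most $\ell$. Pulling this homotopy back, we see that every $\mu\in[\mu_0,\mu']$ with $a/a'<\pi/\ell$ is good. After finitely many such steps $\mu_0$ is good. Now (C1) applies.
\end{proof}

\subsection{Proof of Theorem \ref{asph}}

We use Allcock's criterion \cite[Sections 5--7]{All13}, in the form established by the proof of his Theorem 7.2. Consider a locally finite hyperplane arrangement in complex hyperbolic space. Suppose that at each point the complement $T^\circ$ of the tangent arrangement is aspherical and $\widehat T$ is CAT(0). Then the complement of the arrangement is aspherical.

A del Pezzo surface of degree $1$ is the double cover of a quadric cone $\{q=0\}\subset\CC P^3$, branched at the vertex and along a smooth curve $\{q=f=0\}$, with $f$ cubic. Such curves correspond, with the same automorphism groups, to the cubic threefolds $\{x_0q+f=0\}$ whose only singularity is one point of type $A_2$; see \cite{CJL12}. Since $M_8$ is a finite \'etale cover of the moduli stack $\mathcal S$ of these threefolds, it suffices to show that $\mathcal S$ is aspherical.

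By Allcock--Carlson--Toledo \cite[Sections 7--8]{ACT11}, the moduli orbifold of smooth cubic threefolds is $(\BB^{10}\setminus\mathcal H)/\Gamma$. Here $\mathcal H$ is the union of the mirrors of the roots of an Eisenstein lattice. The period map extends to an isomorphism from the moduli space of stable cubics to the quotient of the complement of the chordal mirrors. Let $G_x$ be the group generated by the triflections in the mirrors through $x$. A stable cubic with period $x$ has deformation space the germ of $\BB^{10}/G_x$ and automorphism group $\Gamma_x/G_x$, and it lies in $\mathcal S$ exactly when $G_x=G_4$. Thus $\mathcal S$ is covered by the complement of the remaining mirrors in the ball $\BB^8$ fixed by such a $G_4$.

By the classification of Eisenstein root lattices \cite{All09}, every $G_x$ is a product of copies of $\ZZ_3,G_4,G_{25},G_{32}$. So a tangent arrangement in $\BB^8$ is an orthogonal product of a trivial factor, mirror arrangements of these groups, and the restriction of one such arrangement to the fixed space of $G_4$. The mirror arrangements satisfy Allcock's hypotheses by (L2), Theorem \ref{cat}, and the asphericity of $V^\circ$.

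The restriction has dimension at most $2$, so its complement is aspherical. The CAT(0) condition needs checking only in dimension $2$, which arises from $G_{32}$. There the restriction contains the four mirrors of an orthogonal copy of $G_4$, because the orthogonal complement of $D_4$ in the lattice $E_8$ is $D_4$. They form a regular tetrahedron in $\CC P^1$, so every complex line is within angle $\pi/4$ of a line of the arrangement. This implies the CAT(0) condition by \cite[Theorem 8.1]{PP16}. \qed

\section{The monotone surfaces $X_6$, $X_7$ and $X_8$}\label{s:mon}

In this section $u$ is monotone and $\mM_k=\mM_u$. The set $\Sigma_J$ contains all exceptional spheres of $X_{k-1}$, and $M_k\to M_{k-1}$ is the pull-back of $\mU\to\mM_{k-1}$. For $k=7,8$ the latter map is not a fibration, and we must study its degenerations.

\subsection{The local structure of $\Sigma_J$}

Consider a family $J_b$, $b\in B$. Say that $\Sigma$ is {\bf trivial} at $(b_0,x_0)$ if a fiberwise homeomorphism near this point makes the pair $(X_{k-1},\Sigma_b)$ independent of $b$. The exceptional spheres vary smoothly with $b$. So away from $R$, triviality holds wherever they cross normally.

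On $X_7$, two exceptional spheres meet more than once only if their classes are $E$ and $E'=-K-E$, and then $E\cdot E'=2$. A singular anticanonical cycle is either such a pair, or a sphere with one node or one ordinary cusp. Since $K^2=2$, no two of these cycles share a singular point. Since $-K\cdot E=1$, we have $R\cap E=E\cap E'$, and no third exceptional sphere meets this set.

\begin{lma}\label{triv}
For $k=8$, $\Sigma$ is trivial at every point of $R$ other than a tangency of a pair $E,E'$.
\end{lma}

\begin{proof}
Let $C$ be the cycle singular at $x_0$. By Gromov compactness, only cycles close to $C$ contribute to $R$ near $x_0$. In the first two cases below, automatic transversality \cite{IS99} shows that the nearby spheres of class $-K$ form a smooth family with one complex parameter $\eps$ over $B$.

{\bf Case (i).} $C$ is a nodal sphere. Its normal bundle has degree $0$, so a nonzero infinitesimal deformation vanishes nowhere. Hence the position of the node is an immersive function of $\eps$.

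{\bf Case (ii).} $C$ is a cuspidal sphere. In suitable coordinates it is parametrized by $h(t)=(t^2,t^3)+O(|t|^4)$. Its infinitesimal deformations are $dh(Y)$, with $Y$ a meromorphic vector field having a simple pole at $0$ \cite{IS99}. Give $t$ weight $1$ and $\eps$ weight $2$, and let $O_j$ denote terms of weight at least $j$. The family is then
\[
h_\eps(t)=(t^2+2\eps+O_3,\ t^3+3\eps t+O_4).
\]
The equation $dh_\eps(t)=0$ has a nondegenerate solution at $(t,\eps)=(0,0)$. So the cusp persists for nearby $b$, and the expansion holds in coordinates depending smoothly on $b$.

Substitute $t=r\tau$ and $\eps=r^2e$ with $|e|=1$, and divide the two components by $r^2$ and $r^3$. The result is smooth up to $r=0$, where it has a transverse double point at $(-e,0)$. So the node of $h_\eps$ is at $(-\eps,0)+O(|\eps|^{3/2})$, and the error has derivative $O(|\eps|^{1/2})$. Thus $R_b$ is a graph over the first axis, continuous in $b$.

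{\bf Case (iii).} $C=E\cup E'$, with transverse intersections. Gluing at the other intersection point \cite[Chapter 10]{MS12} parametrizes the relevant cycles as $C_\eps$, bijectively and continuously in $(\eps,b)$, with $C_0=E\cup E'$. Near $x_0$, each $C_\eps$ has a branch $S_\eps$ close to $E$ and a branch $S_\eps'$ close to $E'$. For $\eps\ne\eps'$, the points $S_\eps\cap S'_{\eps'}$ and $S'_\eps\cap S_{\eps'}$ account for all of $C_\eps\cdot C_{\eps'}=2$. So the $S_\eps$ are pairwise disjoint, and so are the $S'_\eps$. By invariance of domain, $(\eps,\eps')\mapsto S_\eps\cap S'_{\eps'}$ is a fiberwise topological chart. In it, $\Sigma=\{\eps\eps'(\eps-\eps')=0\}$.
\end{proof}

\subsection{Triple points and tangencies}

Call $b$ {\bf ordinary} if the exceptional $J_b$-spheres cross normally. Put $F_b=X_{k-1}\setminus\Sigma_b$, and for $O\subset B$ put $\mU_O=\bigcup_{b\in O}\{b\}\times F_b$.

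\begin{prp}\label{lef}
Let $k=7,8$. Take a family in $\mA_{\bar u}$ over the closure of an open ball $B$ of dimension at most $3$, and an ordinary $b_0\in B$. After an arbitrarily $C^0$-small perturbation fixing $J_{b_0}$, the inclusion $F_{b_0}\to\mU_B$ is $2$-connected.
\end{prp}

\begin{proof}
Perturbations of $J$ move distinct exceptional spheres independently. So we may assume that the non-ordinary parameters form a submanifold $\Lambda$ of codimension $2$. At each of them there is exactly one triple point or exactly one tangency, and it is unfolded transversally. We first find local models.

{\bf Triple points.} The three spheres are pairwise transverse. Take two as the axes, so that the third is the graph of a local diffeomorphism. After reparametrizing $x$,
\begin{equation}\label{m1}
\Sigma=\{xy(x+y-s)=0\},
\end{equation}
where $s=s(b)$ is a submersion defining $\Lambda$. In $(x,y,s)$-space the complement is homotopy equivalent to $T^3$. A fiber with $s\ne0$ is the complement of three general lines, and is equivalent to the $2$-skeleton of $T^3$. Its inclusion is $2$-connected.

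{\bf Tangencies.} Along the tangency locus choose charts with $E=\{y=0\}$ and $J$ standard along $E$. Then $E'$ is the graph of a function $\phi_b$ with $|\bar\partial\phi_b|\le C|\phi_b|$. Center $x$ at the zero of $\partial\phi_b$ and rescale $y$. This gives
\[
\phi_b(x)=x^2-s+O(|x|^3+|sx|),
\]
with $s$ as before. Cut off the error term in the region $|x|^4+|s|^2\le\eta^4$, for small $\eta$. This moves $E'$ by $O(\eta^2)$ in $C^1$. For $s\ne0$ there are still exactly two transverse intersections, and at those in this region $|\bar\partial\phi_b|=O(\eta)|\partial\phi_b|$. So after changing $J$ by $O(\eta)$, both spheres are holomorphic and $J$ is standard near the tangency. Extend the chart along each sphere by a tubular neighborhood modeled on $\mathcal O(-1)$, and interpolate as in Step 2 of Proposition \ref{down}. Then $J$ is integrable near $E\cup E'$ for small $s$. These changes are $C^0$-small and supported over a small neighborhood of the tangency locus, so they create no new degenerations.

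For $C=E\cup E'$ we have $H^1(\mathcal O_C(C))=0$, and $H^0(\mathcal O_C(C))$ restricts isomorphically to $H^0(E,\mathcal O(1))$. The nearby cycles are therefore given locally by $f(x,y;\sigma,b)=0$, with $\sigma\in\CC^2$. Here $f=y(y-x^2+s)$ at $\sigma=0$, and $(f,f_x)$ has invertible $\sigma$-derivative. Solve $f=f_x=0$ for $\sigma$. At $s=0$ the remaining equation $f_y=0$ has linear part $2y$. So $R_b$ is the graph of a holomorphic function of $x$. It meets each of $E,E'$ exactly where $x^2=s$, with multiplicity one if $s\ne0$ by Case (iii) above. By Hurwitz's theorem the function is $\kappa\cdot(x^2-s)$, with $\kappa$ nowhere $0$ or $1$. A fiberwise homeomorphism makes $\kappa$ constant, so
\begin{equation}\label{m2}
\Sigma=\{y(y-w)(y-\kappa w)=0\},\qquad w=x^2-s .
\end{equation}

Let $Z$ be the complement of these three lines in the $(w,y)$-plane. The total complement is $\CC\times Z$. A fiber with $s\ne0$ is the double cover of $Z$ branched along $Z_0=Z\cap\{w=-s\}$. Up to homotopy, its inclusion is the fold map $Z\cup_{Z_0}Z\to Z$. This map has a section, and it is bijective on $\pi_1$ because $\pi_1(Z_0)\to\pi_1(Z)$ is onto. So it is $2$-connected.

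{\bf From local to global.} By Siebenmann's isotopy theorem \cite[Section 6]{Sie72}, the local trivializations of $\Sigma$ can be merged along any compact part of a fiber. Hence $\mU_B$ is a product near an ordinary parameter. Near a point of $\Lambda$, it is a product outside a small ball, inside which \eqref{m1} or \eqref{m2} holds. Both models are weighted homogeneous, so restricting them to the ball does not change the homotopy types. Moreover, $2$-connected maps are stable under homotopy pushouts.

So $B$ has a basis of contractible open sets $O$ such that $F_b\to\mU_O$ is $2$-connected for every ordinary $b\in O$. All inclusions $\mU_{O'}\to\mU_O$ are then $2$-connected. The space $\mU_B$ is the homotopy colimit of the $\mU_O$, over a poset whose nerve is equivalent to $B$ \cite{DI04}. By van Kampen's theorem, $\pi_1(\mU_O)\cong\pi_1(\mU_B)$. Pass to universal covers. The homology spectral sequence shows that $\operatorname{colim}H_2(\widetilde\mU_O)\to H_2(\widetilde\mU_B)$ is onto. The maps in this connected diagram are all onto, so each term surjects onto the colimit. The Hurewicz theorem finishes the proof.
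\end{proof}

\subsection{Proof of Theorem \ref{mon}}

The space $M_4$ is a point, and $\mM_4$ is weakly contractible \cite{Sei08,Eva11}. On $X_4$ and $X_5$, two exceptional classes have intersection at most $1$, and no three meet pairwise. So for $k=5,6$, the map $\mU\to\mM_{k-1}$ is a fiber bundle. By Proposition \ref{down}, $M_5\to\mM_5$ and then $M_6\to\mM_6$ are weak equivalences. Both $M_5\cong M_{0,5}$ and $M_6$ are aspherical.

Let $k=7$ or $8$. Assume that $\pi_1(M_{k-1})\cong\pi_1(\mM_{k-1})$ and $\pi_2(\mM_{k-1})=0$. Take as base point a general del Pezzo surface. It is ordinary; let $F$ be the fiber over it. Consider a sphere in $\mU$, or a disc in $\mU$ with boundary in $F$, or a loop in $\mU$ that contracts in $\mM_{k-1}$. Each factors through $\mU_B$ for a family over a ball of dimension at most $3$. It continues to do so under $C^0$-small perturbations. Proposition \ref{lef} therefore shows that $\pi_2(F)\to\pi_2(\mU)$ is onto and that
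\[
1\to\pi_1(F)\to\pi_1(\mU)\to\pi_1(\mM_{k-1})
\]
is exact. The sequence $\pi_1(F)\to\pi_1(M_k)\to\pi_1(M_{k-1})\to1$ is exact by \cite[Lemma 1.5]{Nor83}, since $M_k\to M_{k-1}$ is a smooth surjection with connected fibers. Comparing the two sequences gives $\pi_1(M_k)\cong\pi_1(\mU)$.

Finally, $\pi_2(F)\to\pi_2(\mU)$ factors through $\pi_2(M_k)$, which vanishes by \cite{Har} and Theorem \ref{asph}. So $\pi_2(\mU)=0$. Proposition \ref{down} transfers both conclusions to $\mM_k$. \qed

\section{The rank of $\pi_1(Symp(X,\w))$}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{rank}}

For $1\le k\le4$ the group $Symp_h$ is connected \cite{LLW15}, and its fundamental group is free Abelian of rank $\binom{k+1}2-r^+$ \cite{LL}. All components of $\Gamma_L$ are then of type $\aA$, so this rank is $\rho$. For monotone forms with $5\le k\le8$ we have $\rho=0$, and Section \ref{s:mon} applies.

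Now let $k\ge5$, and let $u=[\w]$ be reduced and not monotone. Let $n$ be the rank of the component of $\Gamma_L$ containing $l_k$, with $n=0$ if $l_k\notin\Gamma_L$. Passing to $\bar u$ deletes the end vertex $l_k$ of the Dynkin diagram, so $\rho$ drops by $k-n$. The components of $\Sigma_J$ have the classes $\alpha+E_k$, where $\alpha\in\Gamma_L$ and $\alpha\cdot E_k=1$. There are two cases.

{\bf Case (i).} The component is empty or $\aA_n$. Then $\Sigma_J$ consists of $n$ disjoint exceptional spheres. Its complement $F$ is simply connected, and $\pi_2(F)$ is the orthogonal complement of their classes.

{\bf Case (ii).} The component is $\DD_{k-1}$, spanned by the $l_i$ with $i\ne2$. Then $\Sigma_J$ consists of $k-2$ disjoint pairs of spheres, in the classes $E_j$ and $H-E_1-E_j$ for $1<j<k$. To identify its complement $F$, take the blow-up of very general points of a smooth cubic, which lies in $\mA_{\bar u}$ by Lemma \ref{tame}(b). Then $F$ is an $S^2$-bundle over a sphere with $k-2\ge3$ punctures. So $\pi_1(F)$ has trivial center, and $\pi_2(F)=\ZZ(H-E_1)$.

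In both cases $\Sigma_J$ has normal crossings for all $J$, so $\mU\to\mM_{\bar u}$ is a bundle with fiber $F$. Also $\pi_2(F)\cong\ZZ^{k-n}$ injects into $H_2(X_{k-1})$.

The connecting map $\pi_2(\mM_{\bar u})\to\pi_1(F)$ has central image, so it is zero. The map $\pi_3(\mM_{\bar u})\to\pi_2(F)$ is zero too. Indeed, a class $A$ in its image is the orbit of a point under a family of diffeomorphisms $e:S^2\times X_{k-1}\to X_{k-1}$. For $x\in H^2(X_{k-1})$ we get $0=\int e^*x^3=3(x\cdot A)\,x^2$, which forces $A=0$. Proposition \ref{down} now gives an exact sequence
\[
0\to\ZZ^{k-n}\to\pi_2(\mM_u)\to\pi_2(\mM_{\bar u})\to0 ,
\]
and Theorem \ref{main} follows by induction.

\medskip
For Corollary \ref{rank}, the minimal surfaces are covered by \cite{LL}. For $X_k$ we must show that $\rk\pi_0(Symp_h)=r^+-\sum\binom{n_i+1}2$. Components of type $\aA$ contribute $0$ to the right side, and a step of type (i) does not change $\pi_0(Symp_h)$. There is at most one other component.

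If it is $\DD_n$, then $\pi_0(Symp_h)$ is, up to a finite center, the pure braid group of $n$ points on the sphere \cite[Theorem 1.5]{LLW}. Its rank is $n(n-3)/2=n(n-1)-\binom{n+1}2$.

If it is $\EE_n$, steps of type (i) and Theorem \ref{mon} give $\pi_0(Symp_h)=\pi_1(M_n)$. Fix the first four points. Then $M_n$ is the complement in $(\CC P^2)^{n-4}$ of $r^+(\EE_n)-\binom n2-4$ irreducible hypersurfaces. There is one for each root of positive degree, other than the four involving only the fixed points. Their classes span $H^2$, so $b_1(M_n)=r^+(\EE_n)-\binom n2-4-(n-4)$, as required. \qed

\subsection{Proof of Theorem \ref{sharp}}

On $X_{10}$ take $u=H-\sum c_iE_i$, with $c_1>\dots>c_{10}$ close to $3/10$ and $\sum c_i=3$. Then $u^2>0$, $K\cdot u=0$, and all $u\cdot l_i>0$, so $\Gamma_L=\emptyset$. Let $v$ be a nearby positive class. By the previous proof, $\mM_v$ is simply connected and $H_2(\mM_v)=\ZZ^{55}$.

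Let $\mV\subset\mM_v$ be the open set of structures with no cycle of class $-K$. Let $\mT_{10}\subset\mM_v$ be the set with an embedded holomorphic torus of that class. Such walls of $(-1)$-tori were studied in \cite{SS20}. As $K^2=-1$, the torus is the only cycle in its class and has no infinitesimal deformations. So $\mV\cup\mT_{10}$ is open, and $\mT_{10}$ is a closed co-oriented submanifold of it of codimension $2$.

\begin{lma}\label{wall}
The inclusion $\mV\cup\mT_{10}\to\mM_v$ is $3$-connected, and $\pi_i(\mV)\cong\pi_i(\mM_u)$ for $i\le2$.
\end{lma}

\begin{proof}
These sets are open, so it suffices to compare their mild members. A mild $J\in\mA_u$ lies in $\mV$, by Lemma \ref{tame}(b) and $K\cdot u=0$.

Let $J\in\mA_v$ be mild. By the same lemma, all positive classes near $u$ tame $J$, so $u\cdot C\ge0$ for every $J$-curve $C$. If equality holds, then $C^2<0$ and $C$ must be a $(-1)$-torus. In that case $C+K$ has square $0$ and is orthogonal to $u$, so $C=-K$. Hence $J\in\mV\cup\mT_{10}$. Moreover, if $J\in\mV$ then $u$ is positive on all $J$-curves.

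For mild $J\in\mV$ it remains to find an embedded curve $Z$ with $K\cdot Z>0$. Then $u-tZ$ is positive for small $t>0$, so it tames $J$, and (F4) gives $J\in\mA_u$. If there is a $(-1)$-torus, take it as $Z$. Otherwise consider the $W$-orbit of the reduced class
\[
9H-3(E_1+\dots+E_8)-2(E_9+E_{10}).
\]
Each $A$ in the orbit has $A^2=K\cdot A=1$ and is positive on exceptional classes. It has a $J$-cycle, by Taubes' theorem and wall crossing (see \cite{LL01}). If there is a $(-2)$-sphere $C$, choose $A$ with $A\cdot C>0$. Then $A$ is positive on all curves, so $A^2=1$ forces its cycle to be one simple curve. If this curve is singular, it has negative index, which mildness forbids when $C$ exists. When $C$ does not exist, at least one of two choices of $A$ gives an embedded curve.
\end{proof}

\begin{lma}\label{tori}
The space $\mT_{10}$ is connected and $H_1(\mT_{10};\QQ)=0$.
\end{lma}

\begin{proof}
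For $j=8,9$, let $\mT_j$ classify pairs $(J,T)$ on $X_j$, where $J$ is tamed by the truncation $v_j$ of $v$ and $T$ is an embedded $J$-torus of class $-K$. Repeat the proof of Proposition \ref{down}, using charts in which $T$ is a complex line and perturbations that keep $T$ holomorphic. For $j=9,10$ we get a $3$-connected map from $\mT_j$ to the universal torus over $\mT_{j-1}$.

By automatic transversality, $\mT_8\to\mM_{v_8}$ is a submersion. Its base is simply connected. Restrict it to a generic disc through a general del Pezzo surface. Reducible or cuspidal anticanonical cycles occur at finitely many parameters. At these the fiber is nonempty, since the cycle through a generic point is an embedded torus. Elsewhere all anticanonical cycles are embedded tori or nodal spheres. By gluing \cite{Sik03} they form a bundle of closed surfaces, in which the nodal spheres form a finite covering of the base. So away from the special parameters, $\mT_8$ is a bundle whose fiber is that of the algebraic pencil, a sphere with $12$ punctures.

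Small loops about the special parameters lift to contractible loops, by local sections. Hence $\mT_8$ is connected, and $\pi_1(\mT_8)$ is generated by the $12$ meridians of the algebraic pencil. Their product is $1$. They are conjugate, because nodal cubics with eight marked points form an irreducible variety. So $H_1(\mT_8;\QQ)=0$. The monodromy of the pencil is $SL_2(\ZZ)$, which has no coinvariants in $H_1(T;\QQ)$. Thus $H_1(\,\cdot\,;\QQ)$ also vanishes for $\mT_9$ and $\mT_{10}$.
\end{proof}

Take a general complex $X_9$, with its unique anticanonical curve $T$, and move the tenth point over a sphere meeting $T$ transversally once. After a small perturbation, this is a sphere in $\mV\cup\mT_{10}$ meeting $\mT_{10}$ transversally once. So a meridian of $\mT_{10}$ contracts in $\mV$. By Lemmas \ref{wall} and \ref{tori} it normally generates $\pi_1(\mV)$, so $\mV$ is simply connected. The Gysin sequence, which is the Alexander--Pontrjagin duality used in \cite{LL}, reads
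\[
0=H_1(\mT_{10};\QQ)\to H_2(\mV;\QQ)\to\QQ^{55}\to H_0(\mT_{10};\QQ)=\QQ\to0 .
\]
Therefore $\mM_u$ is simply connected and $\pi_2(\mM_u)$ has rank $54$. \qed

\subsection{Some remarks}

For $4\le k\le8$, Corollary \ref{rank} can be written in terms of $(-2)$-spheres as
\[
\rho=N_\w+\rk\pi_0(Symp_h(X_k,\w))-b_1(M_k),
\]
with the values below.
\[
\begin{array}{c|ccccc}
k&4&5&6&7&8\\ \hline
\Gamma_L\text{ for }\w_{mon}&\aA_4&\DD_5&\EE_6&\EE_7&\EE_8\\
b_1(M_k)&0&5&15&35&84\\
N_\w\text{ for generic }\w&10&20&36&63&120\\
\pi_1(Symp)\text{ for generic }\w&\ZZ^{10}&\ZZ^{15}&\ZZ^{21}&\ZZ^{28}&\ZZ^{36}
\end{array}
\]
We have not determined the higher homotopy groups of $Symp(X_k,\w_{mon})$ for $k=7,8$, since Proposition \ref{lef} treats only families of dimension at most $3$. Nor do we have a formula for general non-positive forms. Theorem \ref{sharp} suggests that such a formula must involve curves of positive genus.

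\end{document}
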